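# Optimal degenerations of Fano varieties and the asymptotics of the inverse Monge–Ampère flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the optimal destabilizer of the $L^2$-normalized Ding invariant of an arbitrary K-unstable Fano variety. It is the truncation of a unique valuation, whose graded ring is finitely generated and defines a klt Fano degeneration. On every Fano manifold, this valuation gives an explicit formula for the inverse Monge–Ampère flow with uniform error $o(t)$, and it determines the limiting distribution of the Ricci potential. We also prove that every Fano variety degenerates in two steps to one carrying a Mabuchi soliton, which has logarithmic poles when the truncation is nontrivial.

## 1. Introduction

A *Fano variety* is a complex projective klt variety $X$, of dimension $n$, with $-K_X$ ample. Suppose first that $X$ is smooth. For a Kähler form $\omega\in2\pi c_1(X)$ of volume $V$, define $\rho$ by $\mathrm{Ric}\,\omega-\omega=i\partial\bar\partial\rho$ and $\int e^\rho\omega^n=V$. Collins, Hisamoto and Takahashi [CHT] introduced the inverse Monge–Ampère flow
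$$\dot\phi_t=1-e^{\rho_t},\qquad \omega_t=\omega_0+i\partial\bar\partial\phi_t,\qquad\phi_0=0.$$
They proved that it exists for all time and decreases $\mathcal R(\omega)=V^{-1}\int(e^\rho-1)^2\omega^n$. They predicted that its limit is governed by an optimizer of
$$\kappa(X)=\sup_{(\mathcal X,\mathcal L)}\max\Big\{0,\frac{-\mathbf D(\mathcal X,\mathcal L)}{\|(\mathcal X,\mathcal L)\|_2}\Big\},$$
where $\mathbf D$ is the Ding invariant of a test configuration. They confirmed this for torus-invariant metrics on toric manifolds, where Yao [Y1] had found the optimizer. In that setting they also predicted singular Mabuchi solitons, and a loss of mass caused by Lelong numbers of the limit.

**Previous results.** For general Fano manifolds, Hisamoto [H2] and Xia [Xia] proved
$$\lim_{t\to\infty}\mathcal R(\omega_t)=\inf_\omega\mathcal R(\omega)=\kappa(X)^2.\tag{1.1}$$
Xia found a unique optimizer among finite-energy geodesic rays, without an algebraic description. Klemyatin [K1] proved $\phi_t=O(t)$, and Yao [Y2] bounded $\rho_t$ from above. When a Kähler–Einstein metric exists, the flow converges smoothly [Y2, K2]; see [CDL] for singular varieties.

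For the Kähler–Ricci flow there is a theory of optimal degenerations [CSW, DS, HL2, BLXZ], extended by Wang [W] to functionals defined by strictly monotone log-convex functions. That theory, and the existence theorems for weighted solitons [HL1, BLXZ], concern strictly positive weights. The weight in the $L^2$ problem can vanish on an open set, already for toric manifolds [Y1].

**Results.** Let $R=\bigoplus R_m$ with $R_m=H^0(X,-mK_X)$. Degrees are always sufficiently divisible. Let $\mathrm{Val}$ be the set of real valuations with finite log discrepancy $A$, including the trivial one. For $v\in\mathrm{Val}$, let $\mathrm{DH}_v$ be the limiting distribution of the vanishing orders $v(s)/m$ on $R_m$, and let $\tau(v)=\sup v(s)/m$. Call $v$ *special* if it is quasi-monomial, $\mathrm{gr}_vR$ is finitely generated, and $\operatorname{Proj}\mathrm{gr}_vR$ is klt. Put
$$\Theta(v,c)=A(v)-c+\frac12\int(c-x)_+^2\,\mathrm{DH}_v(dx),\qquad (v,c)\in\mathrm{Val}\times\mathbb R .$$

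**Theorem A.** *Let $X$ be a Fano variety and $\kappa=\kappa(X)$.*

1. *$\Theta$ has a unique minimizer $(v,c)$. The valuation $v$ is special, and $a:=c-A(v)$ equals $1+\kappa^2$.*
2. *If $X$ is K-semistable, then $v$ is trivial and $c=1$. Otherwise the filtration $s\mapsto\min\{v(s),cm\}$, $s\in R_m$, maximizes $-\mathbf D/\|\cdot\|_2$ among all filtrations, with value $\kappa$. The maximizer is unique up to scaling, translation and equivalence.*
3. *$\kappa$ is an algebraic number. If $X$ is K-unstable and $c\ge\tau(v)$, then $v$ is divisorial, $\kappa^2\in\mathbb Q$, and $\kappa$ is attained by a special test configuration.*

We have $\mathrm{DF}\ge\mathbf D$, with equality on special test configurations. So in the last case the supremum in Donaldson's formula for the Calabi functional [H3] is attained as well.

**Theorem B.** *Let $X$ be a Fano manifold. Fix a basis $(s_i)$ of $R_m$ compatible with $v$ and a smooth Hermitian metric on $-K_X$. For every initial metric, the flow satisfies*
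$$\phi_t=t+\min_{0\le r\le t}\ \frac1m\log\sum_ie^{r(v(s_i)-mc)}|s_i|^2+o(t)\qquad\text{uniformly on }X .$$
*Let $\nu_X$ be the law of $(c-x)_+$ under $\mathrm{DH}_v$, and let $\nu_\omega$ be the law of $e^\rho$ under $\omega^n/V$. Every Kähler form $\omega\in2\pi c_1(X)$ satisfies*
$$\mathcal R(\omega)\ge\kappa^2+W_2(\nu_\omega,\nu_X)^2,\tag{1.2}$$
*where $W_2$ is the Wasserstein distance. In particular $\nu_{\omega_t}\to\nu_X$.*

The measure $\nu_X$ has an atom at $0$ of mass $\mathrm{DH}_v[c,\infty)$. This is the general form of the lost mass in [CHT].

Now let a torus $\mathbb T$ act effectively on a Fano variety $Y$, with canonical moment polytope $P$ and Duistermaat–Heckman measure $\mathrm{DH}_{\mathbb T}$. A *weight* is a continuous function $g\ge0$ on $P$ with $\int g\,\mathrm{DH}_{\mathbb T}=1$. Let $\mu_0$ be the probability measure defined by a Fubini–Study metric on $-K_Y$, invariant under the compact torus, with curvature $\omega_0$. A *$g$-soliton* is an invariant $\omega_0$-psh function $u$ with $e^{-u}\in L^1(\mu_0)$ and
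$$\mathrm{MA}_g(u)=\mu_u:=e^{-u}\mu_0\Big/\int e^{-u}\mu_0 .$$
Here $\mathrm{MA}_g(u)=g(\mathsf m_u)\,\omega_u^n/V$ is the non-pluripolar weighted measure of [BW], and $\mathsf m_u$ is the moment map. For
$$g(\alpha)=(a-\langle\alpha,\xi\rangle)_+\tag{1.3}$$
the equation reads $e^\rho=(a-\langle\mathsf m_u,\xi\rangle)_+$. This is Mabuchi's soliton equation where $g>0$. Semistability and stability of $(Y,\mathbb T,g)$ are defined in §2.

**Theorem C.** *Let $X$ be a Fano variety, let $X_0=\operatorname{Proj}\mathrm{gr}_vR$, and let $\xi$ be the vector field on $X_0$ induced by $v$. Define $g$ by (1.3).*

1. *$X_0$ is semistable for $g$. It has a $\xi$-equivariant special degeneration to a stable triple $(Y,\mathbb T,g)$, and $\kappa(X)=\kappa(X_0)=\kappa(Y)$.*
2. *$Y$ carries a $g$-soliton. If $c>\tau(v)$, it is bounded. If $c<\tau(v)$, it has positive Lelong numbers at the fixed points where the Hamiltonian of $\xi$ exceeds $a$, and such points exist.*
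3. *Suppose $X$ is smooth and both degenerations are products, as happens for every toric $X$. Start the flow at a metric invariant under the compact torus. Then, modulo $\mathbb T$, every sequence $\omega_{t_j}$ with $t_j\to\infty$ subconverges as currents to a soliton as in (2).*

Part (3) proves the prediction about Lelong numbers at the end of [CHT]. Part (2) rests on the following existence theorem, which allows the weight to vanish.

**Theorem D.** *For any weight $g\geq 0$, a stable triple $(Y,\mathbb T,g)$ admits a $g$-soliton.*

We do not prove uniqueness of $Y$, regularity of the soliton when $g$ has zeros, or geometric convergence of the flow to $Y$ when $Y\neq X$.

The algebraic part follows the strategy of [HL2, BLXZ], but obtains the minimizer by showing that minimizing sequences are Cauchy. The proof of Theorem D uses destabilizing rays as in [BBJ, DZ] and quantization as in [Zh].

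## 2. Algebraic preliminaries

Let $Z$ be a Fano variety with an effective action of a torus $\mathbb T$, possibly trivial. Let $\mathfrak t$ be the real span of its cocharacters. Write $R_m=\bigoplus_\alpha R_{m,\alpha}$ for the canonical weight decomposition, and $N_m=\dim R_m$.

### Filtrations

We identify a linearly bounded multiplicative filtration of $R$ with its order function $\chi$. The filtrations $\chi+c$ and $\min(\chi,c)$ take the values $\chi(s)+cm$ and $\min\{\chi(s),cm\}$ on $R_m$.

Two invariant filtrations $\chi,\chi'$ have a common compatible basis $(s_i)$ of $R_m$ consisting of weight vectors. The empirical measures of the points $(\alpha_i,\chi(s_i),\chi'(s_i))/m$ converge to a compactly supported probability measure $\mathrm{DH}_{\mathbb T,\chi,\chi'}$, in coordinates $(\alpha,x,y)$. Indeed, each $\langle\alpha,\eta\rangle+px+qy$ with $p,q\ge0$ defines a filtration, so all moments converge by [BC]. Marginals are denoted by dropping subscripts. The filtrations are *equivalent* if $x=y$ almost everywhere. The *geodesic* between them is given by $(1-r)x+ry$.

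The values of $\chi'$ on the basis are the jumping numbers of the filtrations it induces on the pieces $\mathrm{gr}^\lambda_\chi R_{m,\alpha}$. Hence, if $f$ is nondecreasing in $y$, its integral increases with $\chi'$.

Set
$$\varphi_\chi(w)=\sup_{m,\ s\in R_m}\frac{\chi(s)-w(s)}m,\qquad\mathbf L(\chi)=\inf_{w\in\mathrm{Val}}\big(A(w)+\varphi_\chi(w)\big).$$
Then $\mathbf D(\chi)=\mathbf L(\chi)-\int x\,\mathrm{DH}_\chi$, and $\|\chi\|_2^2$ is the variance of $\mathrm{DH}_\chi$. Note that $\chi\le w+\varphi_\chi(w)$ and $\mathbf L(v)\le A(v)$.

We use the following known results.

**(F1)** There is $C_0\geq 1$ with $\tau\le C_0A$. The sets $\{A\le C\}$ are compact for pointwise convergence. Each $w\in\mathrm{Val}$ is the limit of a net of divisorial valuations with bounded $A$ [JM, BlJ].

**(F2)** The filtrations $\chi_l\le\chi$ generated by $\lfloor\chi\rfloor$ on $R_l$ come from test configurations, and $\mathrm{DH}_{\chi_l}\to\mathrm{DH}_\chi$ [BC, BlJ]. The functions $\varphi_{\chi_l}$ are continuous and increase to $\varphi_\chi$ along a divisibility chain. By (F1), $\mathbf L(\chi_l)\uparrow\mathbf L(\chi)$, so $\mathbf L$ is the usual invariant.

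**(F3)** $\mathbf L$ is convex along geodesics [BLXZ, Theorem 3.7].

**(F4)** A finite log canonical threshold of a graded sequence of ideals on a klt variety is computed by a quasi-monomial valuation [Xu].

**(F5)** Let $(Z,\Delta)$ be log Fano and $v$ quasi-monomial, with $\mathbf L_{Z,\Delta}(v)=A_{Z,\Delta}(v)$. Then $v$ is an lc place of a $\mathbb Q$-complement of $(Z,\Delta)$ [W, Lemma 2.10, Theorem 2.13].

**(F6)** Let $v$ be monomial on a log smooth model $(\tilde Z,E)$ and an lc place of a $\mathbb Q$-complement $\Gamma$. Suppose the strict transform of $\Gamma$ dominates an effective ample $\mathbb Q$-divisor containing no stratum of $E$. Then $v$ is special [LXZ, Theorem 4.2].

### Invariant valuations

For $w\in\mathrm{Val}$ put $w^{\mathbb T}(\sum s_\alpha)=\min_\alpha w(s_\alpha)$. On any finite set of sections this agrees with a general $\mathbb T$-translate of $w$. So $w^{\mathbb T}$ is an invariant valuation in the closure of the orbit of $w$, and $A(w^{\mathbb T})\le A(w)$. It is the restriction, along the action map, of the Gauss extension of $w$ to $Z\times\mathbb T$. Hence it is quasi-monomial (Abhyankar) if $w$ is.

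The *toric* valuations $\mathrm{wt}_\eta$, $\eta\in\mathfrak t$, take the value $\langle\alpha,\eta\rangle+mA(\mathrm{wt}_\eta)$ on $R_{m,\alpha}\setminus0$. They are exactly the invariant valuations that are constant on each $R_{m,\alpha}\setminus0$. For a weight $g$ and invariant $w$, let
$$S_g(w)=\int y\,g(\alpha)\,\mathrm{DH}_{\mathbb T,w}(d\alpha,dy),\qquad\beta_g(w)=A(w)-S_g(w).$$
The triple $(Z,\mathbb T,g)$ is *semistable* if $\beta_g\ge0$ on invariant valuations. It is *stable* if, moreover, $\beta_g$ vanishes only on toric valuations. Testing $\mathrm{wt}_{\pm\eta}$ shows that semistability implies $\int\alpha\,g\,\mathrm{DH}_{\mathbb T}=0$. As $\mathrm{DH}_{\mathbb T}$ is absolutely continuous, it also implies $0\in\operatorname{int}P$.

If $w$ is invariant and special, then $\mathrm{gr}_wR$ is equivariantly the anticanonical ring of a Fano variety $Z'$. Its grading by $w-A(w)$ is the canonical grading $\langle\cdot,\eta\rangle$ of a vector field $\eta$ on $Z'$ [HL2, BLXZ]. Let $\mathbb T'$ be the torus generated by $\mathbb T$ and $\eta$. We call $(Z',\mathbb T',\eta)$ the *degeneration* by $w$. Thus
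$$\beta_g(w)=-\int\langle\alpha,\eta\rangle\,g\,\mathrm{DH}_{\mathbb T'},\tag{2.1}$$
and $\dim\mathbb T'>\dim\mathbb T$ unless $w$ is toric.

The following elementary lemma replaces positivity of the weight throughout the paper.

**Lemma 2.1.** *Let $v,w\in\mathrm{Val}$ be invariant, let $0\ne s\in R_{m,\alpha_s}$, and put $z_s=(\alpha_s,v(s),w(s))/m$. Let $f(\alpha,x,y)\ge0$ be continuous and nondecreasing in $y$. For $0<\theta<1$,*
$$\int f\,\mathrm{DH}_{\mathbb T,v,w}\ge(1-\theta)^n\int f\big((1-\theta)z+\theta z_s\big)\,\mathrm{DH}_{\mathbb T,v,w}(dz).$$

*Proof.* Multiplication by $s^k$ embeds $\mathrm{gr}_v^\lambda R_{l,\alpha}$ into $\mathrm{gr}_v^{\lambda+kv(s)}R_{l+km,\alpha+k\alpha_s}$. It raises the filtration induced by $w$ by at least $kw(s)$. Compare jumping numbers and sum over $(\alpha,\lambda)$. Then let $l\to\infty$ with $km/(l+km)\to\theta$, so that $N_l/N_{l+km}\to(1-\theta)^n$. ∎

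## 3. The optimal destabilizer

### A criterion for finite generation

**Proposition 3.1.** *Let $v\in\mathrm{Val}$ be invariant. Let $G(\alpha,x)\ge0$ be continuous with $\int G\,\mathrm{DH}_{\mathbb T,v}=1$. Suppose that for all invariant $w\in\mathrm{Val}$,*
$$A(w)-A(v)\ge\int(y-x)\,G(\alpha,x)\,\mathrm{DH}_{\mathbb T,v,w}.$$
*Then $v$ is special.*

*Proof.* We may assume that $v$ is nontrivial. Write $\varphi=\varphi_v$.

*Step 1: a quantitative inequality.* Fix $\theta>0$ such that $|G((1-\theta)z+\theta z')-G(z)|\le1/2$ for $z,z'\in P\times[0,\tau(v)]$. The affine function $y-x+\varphi(w)$ is nonnegative on the support of $\mathrm{DH}_{\mathbb T,v,w}$ and at each $z_s$. Lemma 2.1 with $f=(y-x+\varphi(w))_+G$ gives
$$A(w)-A(v)+\varphi(w)\ge\varepsilon\Big(\frac{w(s)-v(s)}m+\varphi(w)\Big)\tag{3.1}$$
for every weight vector $s\in R_m$ and $0<\varepsilon\le\theta(1-\theta)^n/2$. Fix such an $\varepsilon$ with $\varepsilon C_0\le1/2$.

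The supremum defining $\varphi$ can be restricted to weight vectors, so $\varphi(w)=\varphi(w^{\mathbb T})$. Therefore (3.1) holds for all $w\in\mathrm{Val}$, invariant or not.

*Step 2: $v$ is quasi-monomial.* As in [BlJ], apply (F4) to the valuation ideals of $v$. After scaling, we get a quasi-monomial $w\ge v$ with $A(w)\le A(v)$. Then $\varphi(w)=0$, and (3.1) forces $w=v$ on weight vectors. So $v=w^{\mathbb T}$ is quasi-monomial.

*Step 3: a complement.* Choose an equivariant log smooth model $\pi:(\tilde Z,E)\to Z$ on which $v$ is monomial. Choose an invariant effective divisor $F$ with $-m\pi^*K_Z-F$ very ample. Its sections form a $\mathbb T$-stable subspace $\mathcal M\subset R_m$, with base ideal $\mathfrak b$. Apply (3.1) to a weight vector $s\in\mathcal M$ with $v(s)=v(\mathfrak b)$. This gives
$$\inf_w\Big(A(w)-\frac\varepsilon mw(\mathfrak b)+(1-\varepsilon)\varphi(w)\Big)\ge A(v)-\frac\varepsilon mv(\mathfrak b).\tag{3.2}$$

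Let $I_l$ be the same infimum with $\varphi$ replaced by its $l$-th approximant from (F2). Since $A-\frac\varepsilon mw(\mathfrak b)\ge A/2$, compactness shows that $I_l$ increases to the left side of (3.2). Each $I_l$ is computed on a log resolution of $\mathfrak b$ and of finitely many base ideals. By Bertini's theorem on that resolution, $I_l$ is unchanged when $\mathfrak b$ is replaced by a general divisor $D\in|\mathcal M|$.

Take $D$ very general and put $\Delta=\frac\varepsilon mD$. Then $(Z,\Delta)$ is log Fano, with $-K_Z-\Delta\sim_{\mathbb Q}-(1-\varepsilon)K_Z$, and $v(D)=v(\mathfrak b)$. We obtain
$$\mathbf L_{Z,\Delta}(v)=\inf_w\big(A_{Z,\Delta}(w)+(1-\varepsilon)\varphi(w)\big)=A_{Z,\Delta}(v).$$
By (F5), $v$ is an lc place of a $\mathbb Q$-complement $\Gamma\ge\Delta$ of $Z$. The strict transform of $D$ dominates a general very ample divisor, so (F6) applies. ∎

### Proof of Theorem A (1) and (2)

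Here $\mathbb T$ is trivial. Let $\Theta_{\min}=\inf\Theta$. The trivial valuation with $c=1$ shows that $\Theta_{\min}\le-1/2$.

*Bounds.* Suppose $\Theta(v,c)\le-1/4$. Then $c\ge A(v)+1/4$, so $\tau(v)\le C_0c$. Apply Lemma 2.1 with $v(s)=0$ and $1-\theta=1/(2C_0)$. It gives $\int(c-x)_+^2\mathrm{DH}_v\ge(2C_0)^{-n}c^2/4$. Hence $c$, $A(v)$ and $\tau(v)$ are bounded on this sublevel set by a constant $C$, and $\Theta_{\min}$ is finite.

*Convexity.* For any filtration $\chi$ and any $w$, the inequality $\chi\le w+\varphi_\chi(w)$ gives
$$\Theta(w,-\varphi_\chi(w))\le A(w)+\varphi_\chi(w)+\frac12\int(-x)_+^2\,\mathrm{DH}_\chi.$$
So $\Theta_{\min}\le\mathbf L(\chi)+\frac12\int(-x)_+^2\mathrm{DH}_\chi$. Apply this along the geodesic from $v-c$ to $w-c'$. By (F3), for $0\le r\le1$,
$$\Theta_{\min}\le(1-r)(A(v)-c)+r(A(w)-c')+\frac12\int\big((1-r)(c-x)+r(c'-y)\big)_+^2\,\mathrm{DH}_{v,w}.\tag{3.3}$$
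At $r=1/2$ this yields
$$Q:=\int\big((c-x)_+-(c'-y)_+\big)^2\,\mathrm{DH}_{v,w}\le4\big(\Theta(v,c)+\Theta(w,c')-2\Theta_{\min}\big).\tag{3.4}$$

*Existence and uniqueness.* Let both pairs lie in $\{\Theta\le-1/4\}$. Apply Lemma 2.1 to $f=\big((c-x)_+-(c'-y)_+\big)_+^2$ with $1-\theta=\delta$, and then exchange the two pairs. For every $0\ne s\in R_m$ and $0<\delta<1$ we get
$$\Big|\Big(c-\frac{v(s)}m\Big)_+-\Big(c'-\frac{w(s)}m\Big)_+\Big|\le2C\delta+\sqrt{Q/\delta^n}.$$
So the left side is at most $C'Q^{1/(n+2)}$.

Choose $s_0\in R_m$ with $v(s_0)=w(s_0)=0$, and fix $k$ with $C/(k+1)\le1/4$. Apply the estimate to $s_0$ and to $ss_0^k$. For these two sections the positive parts may be dropped, since $c,c'\geq 1/4$. Hence
$$|c-c'|+\sup_{m,s}\frac{|v(s)-w(s)|}m\le C''Q^{1/(n+2)}.\tag{3.5}$$
By (3.4) and (3.5), a minimizing sequence is Cauchy for the distance on the left of (3.5). Its limit is a pair $(v,c)$ with $v$ a valuation. The integral in $\Theta$ is continuous for this distance, and $A$ is lower semicontinuous. So $(v,c)$ is a minimizer, and the same inequalities show that it is unique.

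*First variation.* Put $G(x)=(c-x)_+$. At the minimizer, (3.3) is an equality for $r=0$. Differentiating gives
$$A(w)-c'-A(v)+c+\int G(x)\,(c'-y-c+x)\,\mathrm{DH}_{v,w}\ge0.$$
Since $c'$ is arbitrary, $\int G\,\mathrm{DH}_v=1$. Thus $w\mapsto A(w)-\int yG(x)\,\mathrm{DH}_{v,w}$ is minimized at $v$. This function is homogeneous in $w$, so
$$A(w)\ge\int y\,G(x)\,\mathrm{DH}_{v,w}\quad\text{for all }w,\text{ with equality for }w=v.\tag{3.6}$$
By Proposition 3.1, $v$ is special. Moreover
$$\int G^2\,\mathrm{DH}_v=c-A(v)=a,\qquad\Theta_{\min}=-\frac a2,\qquad\int(G-1)^2\,\mathrm{DH}_v=a-1.\tag{3.7}$$

*Optimality.* Let $\chi$ be any filtration. From $\chi\le w+\varphi_\chi(w)$ and (3.6) we get $\mathbf L(\chi)\ge\int yG(x)\,\mathrm{DH}_{v,\chi}$. By Cauchy–Schwarz,
$$-\mathbf D(\chi)\le\int y\,(1-G(x))\,\mathrm{DH}_{v,\chi}\le\sqrt{a-1}\,\|\chi\|_2 .\tag{3.8}$$
For $\chi=\min(v,c)$ we have $y=c-G(x)$ and $\mathbf L(\chi)\le A(v)$. So $-\mathbf D(\chi)\ge a-1=\|\chi\|_2^2$. Together with (F2), this proves $\kappa^2=a-1$.

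If $\kappa>0$ and $\chi$ is a maximizer, equality in (3.8) gives $y=p\min(x,c)+q$ almost everywhere, for some $p>0$ and $q$. So $\chi$ is equivalent to $p\min(v,c)+q$. Finally, K-semistability is equivalent to Ding semistability, that is, to $\kappa=0$. In that case $\Theta_{\min}=-1/2$, so uniqueness shows that $v$ is trivial and $c=1$. ∎

## 4. Asymptotics of the flow

In this section $X$ is smooth and $\omega_0$ is the initial metric. Put
$$\mathrm{MA}(u)=\omega_u^n/V,\qquad\mu_0=e^{\rho_0}\mathrm{MA}(0),\qquad L(u)=-\log\int e^{-u}\mu_0.$$
We measure sections with a metric of curvature $\omega_0$; another choice changes the formula in Theorem B by $O(1)$.

### From integral estimates to uniform estimates

The comparison and domination principles give the following fact:

(∗) If $u,u'$ are bounded $\omega_0$-psh functions and $2\mathrm{MA}(u)\le\mathrm{MA}(u')$ on $\{u<u'\}$, then $u\ge u'$.

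**Lemma 4.1.** *If $\psi$ is bounded and $\omega_0$-psh with $\mathrm{MA}(\psi)=f\mu_0$, then $\operatorname{osc}\psi\le C(1+\log\|f\|_{L^2})$.*

*Proof.* Normalize $\sup\psi=0$ and put $f_r=f\mathbf 1_{\{\psi<-r\}}$. The uniform Skoda estimate gives $\mu_0\{\psi<-r\}\le Ce^{-r/C}$. By Hölder's inequality, $\|f_r\|_{L^{3/2}}\le1/2$ for $r=C'(1+\log\|f\|_{L^2})$. Solve $\mathrm{MA}(\psi')=(2f_r+k)\mu_0$ with a constant $k\in[0,1]$ and $\sup\psi'=0$. Kołodziej's estimate gives $\psi'\ge-C$, and (∗) gives $\psi\ge\psi'-r$. ∎

**Lemma 4.2.** *Let $u_t,u_t'$ be $\omega_0$-psh with values in $[-Kt,0]$. Suppose that $\mathrm{MA}(u_t)\le e^{Kt}\mu_0$ and $\int|u_t-u_t'|\,\mathrm{MA}(u_t)=o(t)$. Then $u_t\ge u_t'-o(t)$ uniformly.*

*Proof.* Fix $0<\varepsilon<1$ and let $\Omega=\{u_t<u_t'-\varepsilon t\}$. For large $t$ we have $\mathrm{MA}(u_t)(\Omega)\le\varepsilon^n/2$. So we can solve
$$\mathrm{MA}(\psi)=2\varepsilon^{-n}\mathbf 1_\Omega\mathrm{MA}(u_t)+k\mu_0,\qquad k\in[0,1],\qquad\sup\psi=-Kt.$$
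By Lemma 4.1, $\psi\ge-C_1t-C_\varepsilon$, where $C_1$ is independent of $\varepsilon$.

Put $u''=(1-\varepsilon)u_t'+\varepsilon\psi-\varepsilon t$. Since $\psi\le u_t'$, we have $\{u_t<u''\}\subset\Omega$. On this set $\mathrm{MA}(u'')\ge\varepsilon^n\mathrm{MA}(\psi)\ge2\mathrm{MA}(u_t)$. By (∗),
$$u_t\ge u''\ge u_t'-\varepsilon(C_1+1)t-C_\varepsilon.\qquad∎$$

### Proof of Theorem B

Put $h_r=\frac1m\log\sum e^{r(v(s_i)-mc)}|s_i|^2$. By Theorem A, the filtration $v-c$ on $\bigoplus_kR_{km}$ is generated in degree $m$. Perturb the numbers $v(s_i)-mc$ by at most $\varepsilon m$ to make them rational. We get a rescaled test configuration $\chi$ with $v-c-\varepsilon\le\chi\le v-c+\varepsilon$.

Let $\psi_r$ be its geodesic ray from $0$ [PS], and let $f=\dot\psi_0$. Then $|\psi_r-h_r|\le\varepsilon r+C_\varepsilon$. By [H1], $f_*\mathrm{MA}(0)=\mathrm{DH}_\chi$. By [Ber], $L(\psi_r)$ is convex, with slope at infinity $\mathbf L(\chi)\le-a+\varepsilon$.

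*The inequality (1.2).* Convexity gives $\int fe^{\rho_0}\mathrm{MA}(0)\le-a+\varepsilon$. With $f_-=\max(-f,0)$, it follows that
$$\int(e^{\rho_0}-f_-)^2\,\mathrm{MA}(0)\le1+\mathcal R(\omega_0)-2a+2\varepsilon+\int f_-^2\,\mathrm{MA}(0).$$
As $\varepsilon\to0$, the law of $f_-$ tends to $\nu_X$, whose second moment is $a$. The right side therefore tends to $\mathcal R(\omega_0)-\kappa^2$. Since $\omega_0$ is arbitrary, this proves (1.2). By (1.1), $\nu_{\omega_t}\to\nu_X$.

*A comparison potential.* Let $p_t$ be the largest $\omega_0$-psh function below $\min(0,h_t)$. Let $(\gamma_r)_{0\le r\le t}$ be the weak geodesic from $0$ to $h_t$. We use three facts from [Da1, Da2], the last of which is established in the proof of the Pythagorean formula:
$$p_t=\min_r\gamma_r,\qquad\mathrm{MA}(p_t)\le\mathrm{MA}(0)+\mathrm{MA}(h_t),\qquad d_2(0,p_t)^2=t^2\int(\dot\gamma_0)_-^2\,\mathrm{MA}(0).$$
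The maximum principle gives $|\gamma_r-\psi_r|\le r(\varepsilon+C_\varepsilon/t)$. Letting $t\to\infty$ and then $\varepsilon\to0$, we get
$$p_t=\min_{0\le r\le t}h_r+o(t),\qquad d_2(0,p_t)^2=at^2+o(t^2),\qquad L(p_t)\le-at+o(t).\tag{4.1}$$

*Comparison with the flow.* The potential $u_t=\phi_t-t$ solves $\dot u_t=-e^{\rho_t}$, which is the gradient flow of $L$. So $\frac d{dt}L(u_t)=-1-\mathcal R(\omega_t)$, and (1.1) gives $L(u_t)=-at+o(t)$.

For a smooth Kähler potential $\psi$, convexity of $L$ and the first variation of $d_2$ give the evolution variational inequality (see [CHT, §4]):
$$\tfrac12d_2(u_t,\psi)^2\le\tfrac12d_2(0,\psi)^2+\int_0^t\big(L(\psi)-L(u_r)\big)\,dr.$$
It extends to continuous $\psi$ by uniform approximation. Take $\psi=p_t$. By (4.1), the right side is at most $(\frac a2-a+\frac a2)t^2+o(t^2)$. Thus $d_2(u_t,p_t)=o(t)$, and [Da1, Theorem 3] gives
$$\int|u_t-p_t|\,\big(\mathrm{MA}(u_t)+\mathrm{MA}(p_t)\big)=o(t).$$

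For $t\geq 1$ we have $-Ct\le u_t\le0$, by [K1] or by [Y2, Theorem 2]. The lower bound $\rho_t\ge L(u_t)-C$ of [CHT, Lemma 4.1] says that $\mathrm{MA}(u_t)\le e^{C-u_t}\mu_0$. The explicit form of $h_t$ gives $p_t\ge-Ct$ and $\mathrm{MA}(p_t)\le e^{Ct}\mu_0$. Lemma 4.2 now applies in both directions, so $\sup|u_t-p_t|=o(t)$. With (4.1), this proves the theorem. ∎

## 5. The two-step degeneration

We compose degenerations by the method of [LWX, HL2].

**Lemma 5.1.** *Let $w$ be a $\mathbb T$-invariant special valuation on $Z$, with degeneration $(Z',\mathbb T',\eta)$. Let $w'$ be a $\mathbb T'$-invariant special valuation on $Z'$, with degeneration $(Z'',\mathbb T'',\eta')$. For small $\varepsilon>0$, there is a $\mathbb T$-invariant special valuation $w_\varepsilon$ on $Z$ which degenerates $Z$ to $Z''$ with vector field $\eta+\varepsilon\eta'$.*

*Proof.* Choose $\mathbb T''$-homogeneous generators of $R(Z'')$. Lift them to weight vectors in $R(Z')$, and then in $R(Z)$. This presents $R(Z)$, $R(Z')$ and $R(Z'')$ as quotients of one polynomial ring by ideals $I$, $\mathrm{in}_\eta I$ and $\mathrm{in}_{\eta'}\mathrm{in}_\eta I$. For small $\varepsilon$, the last ideal equals $\mathrm{in}_{\eta+\varepsilon\eta'}I$ [St, Proposition 1.13].

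So the weight filtration of $R(Z)$ defined by $\eta+\varepsilon\eta'$ has graded ring $R(Z'')$. This ring is a domain of dimension $n+1$, so the filtration is a translate of an Abhyankar valuation $w_\varepsilon$. This valuation has the stated properties. ∎

### Proof of Theorem C (1)

Let $(X_0,\mathbb T_0,\xi)$ be the degeneration by $v$. Let $(Z,\mathbb T)$ be $(X_0,\mathbb T_0)$ or any iterated equivariant special degeneration of it. The law of $g$ under $\mathrm{DH}_{\mathbb T}$ is $\nu_X$, so $\int g=1$ and $\int g^2=a$. Hence the pair $\pi_\xi=(\mathrm{wt}_\xi,a+A(\mathrm{wt}_\xi))$ has $\Theta_Z(\pi_\xi)=-a/2$.

For invariant $w'$, the inequality $\frac12(c'-y)_+^2\ge g\cdot(c'-y)-\frac12g^2$ gives
$$\Theta_Z(w',c')\ge\beta_g(w')-a/2 .\tag{5.1}$$
By Theorem A(1), the minimizer $(w',c')$ of $\Theta_Z$ is special, and it is invariant by uniqueness. If $(Z,\mathbb T,g)$ is semistable, (5.1) shows that the minimizer is $\pi_\xi$, so $\kappa(Z)=\kappa(X)$. If it is not semistable, then (3.6) shows that $\pi_\xi$ is not the minimizer, and (5.1) gives $\beta_g(w')<0$. So a failure of semistability is always detected by an invariant special valuation.

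Suppose $X_0$ is not semistable, and let $w'$ be such a valuation. Apply Lemma 5.1 to $v$ and $w'$, obtaining $v_\varepsilon$ on $X$. By (2.1),
$$\Theta_X\big(v_\varepsilon,a+A(v_\varepsilon)\big)=-a+\frac12\int\big(a-\langle\alpha,\xi+\varepsilon\eta'\rangle\big)_+^2\,\mathrm{DH}_{\mathbb T''}=-\frac a2+\varepsilon\beta_g(w')+O(\varepsilon^2).$$
This contradicts (3.7). So $X_0$ is semistable.

Now suppose that $(Z,\mathbb T,g)$ is semistable but not stable. Choose a non-toric invariant $w$ with $\beta_g(w)=0$. It is special by Proposition 3.1 with $G=g(\alpha)$. Its degeneration $(Z',\mathbb T',g)$ is semistable: otherwise Lemma 5.1 and (2.1) would give $\beta_g(w_\varepsilon)=\beta_g(w)+\varepsilon\beta_g(w')<0$ on $Z$.

The dimension of the torus increases at each such step. After at most $n$ steps we reach a stable triple $(Y,\mathbb T,g)$. By Lemma 5.1, these steps combine into one special degeneration of $X_0$. ∎

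### Proof of Theorem A (3)

By the above, $(a,\xi)$ is the unique minimizer of
$$(a',\eta)\mapsto-a'+\frac12\int(a'-\langle\alpha,\eta\rangle)_+^2\,\mathrm{DH}_{\mathbb T_0}.$$
The density of $\mathrm{DH}_{\mathbb T_0}$ is piecewise polynomial, with rational coefficients on rational polytopes. So this function is semialgebraic over $\mathbb Q$, and $a$ is algebraic.

If $c\ge\tau(v)$, then $g$ is affine on $P$. The equations $\int g\,\mathrm{DH}_{\mathbb T_0}=1$ and $\int\alpha g\,\mathrm{DH}_{\mathbb T_0}=0$ then form a nondegenerate rational linear system for $(a,\xi)$. So $a$ and $\xi$ are rational. A nontrivial $v$ therefore has rational rank one and is divisorial. Finally, $\min(v,c)=v$. ∎

## 6. Solitons for weights that may vanish

Let $(Y,\mathbb T,g)$ be stable, with $\omega_0$ and $\mu_0$ as in the definition of a soliton. A *potential* is an $\omega_0$-psh function invariant under the compact torus. Put $L(u)=-\log\int e^{-u}\mu_0$.

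We use the following weighted pluripotential theory [BW; HL1, §2]. On bounded potentials, $\mathrm{MA}_g(u)$ is a probability measure, linear in $g$. It is local in the plurifine topology and continuous along bounded monotone sequences. Its primitive $E_g$, with $E_g(0)=0$, is increasing, is affine along bounded geodesics, and satisfies $E_g(u)\le\int u\,\mathrm{MA}_g(0)$. These properties pass from smooth positive weights to continuous $g\ge0$, because $|\mathrm{MA}_g-\mathrm{MA}_{g'}|\le\|g-g'\|_\infty\mathrm{MA}$.

Pulling back metrics by $\mathbb T$ gives an action $u\mapsto\eta\cdot u$ of $\mathfrak t$. We normalize it so that, for smooth $u$, the convex function $r\mapsto(r\eta)\cdot u$ has derivative $\langle\mathsf m_u,\eta\rangle$ at $0$. In terms of the weight vectors $s_i$ defining $\omega_0$,
$$\eta\cdot0=\frac1m\log\sum_i e^{\langle\alpha_i,\eta\rangle}|s_i|^2.\tag{6.1}$$
The functional $L$ is invariant. So is $E_g$, because $g\,\mathrm{DH}_{\mathbb T}$ has barycenter $0$.

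Call $u$ *centered* if $\sup u=0\le\sup(\eta\cdot u)$ for all $\eta$. Since $0\in\operatorname{int}P$, the function $\eta\mapsto\sup(\eta\cdot u)$ is proper for bounded $u$. So every bounded potential can be centered by acting by $\mathfrak t$ and adding a constant.

For a subgeodesic $u_t$ of bounded potentials, consider the Hermitian forms
$$H_t(s)=\int_Y|s|^2e^{-(m+1)u_t}\mu_0$$
on $R_m$. They are positively curved: apply [Bn1, BP] on a log resolution, where $R_m$ is the space of sections of an adjoint bundle with a klt twist. The weight spaces are orthogonal, so the same holds on each of them. We use three standard consequences:

- The logarithm of each dual norm is convex in $t$.
- $\log\det H_t$ is concave. For $m=0$ this says that $L(u_t)$ is convex.
- On each interval, $H_t$ dominates the geodesic of Hermitian forms with the same endpoints.

The next lemma is a Demailly–Kollár theorem for $Y$. Its proof follows the idea of [Bn2].

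**Lemma 6.1.** *Let $u_j\le0$ be potentials with $u_j\to u$ in $L^1$. Then $L(u_j)\to L(u)\in[-\infty,0]$. If $L(u)$ is finite, then $e^{-u_j}\to e^{-u}$ in $L^1(\mu_0)$.*

*Proof.* If $L(u)=-\infty$, use Fatou's lemma. Otherwise, let $H_t$ and $H_t^j$ be the forms of $\max(u,-t)$ and $\max(u_j,-t)$, for a fixed $m>0$. By dominated convergence, $e^{-mt}H_t\to0$. So there are $t_0,\varepsilon>0$ with $H^j_{t_0}\le e^{(m-\varepsilon)t_0}H_0$ for all large $j$.

Log-convexity of the dual norms gives $H_t^j\le e^{(m-\varepsilon)t}H_0$ for all $t\ge t_0$. As $R_m$ is base point free, $\mu_0\{u_j<-t\}\le Ce^{-(1+\varepsilon)t}$. So the functions $e^{-u_j}$ are uniformly integrable. ∎

### The energy estimate

**Proposition 6.2.** *There are $\gamma\in(0,1)$ and $C$ such that $L(u)\ge(1-\gamma)E_g(u)-C$ for all bounded centered $u$.*

*Proof.* Suppose not. Then there are bounded centered $\psi_j$ with $t_j:=-L(\psi_j)\to\infty$ and $E_g(\psi_j)\ge-(1+o(1))t_j$.

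*Step 1: a destabilizing ray.* Let $(u^j_t)_{0\le t\le t_j}$ be the geodesic from $0$ to $\psi_j$. Since $\psi_j\le u^j_t\le0$, each $u_t^j$ is centered. Also $L(u_t^j)\le-t$ and $E_g(u_t^j)\ge-(1+o(1))t$. A subsequence converges in $L^1_{\rm loc}$ to a subgeodesic ray $u_t\le0$, with convergence of almost every time slice. By Hartogs' lemma and Lemma 6.1, for almost every $t$,
$$u_t\text{ is centered},\qquad L(u_t)\le-t,\qquad\int u_t\,\mathrm{MA}_g(0)\ge-t.\tag{6.2}$$

Let $\tilde Y$ be an equivariant log resolution. The function $U(\cdot,\zeta)=u_{-\log|\zeta|^2}$ extends to a quasi-psh function on $\tilde Y\times\mathbb D$. For $w\in\mathrm{Val}$, define $W(\sum f_i\zeta^i)=\min(w(f_i)+i)$. If $w$ is divisorial or trivial, let $b(w)=W(U)$ be the generic Lelong number, normalized by $W(\log|f|^2)=W(f)$. Demailly approximation gives [BBJ, Appendix B]
$$0\le b(w)-\tfrac1kW(\mathcal J(kU))\le\tfrac1k\big(A_{\tilde Y}(w)+1\big).$$
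Since $Y$ is klt, $A_{\tilde Y}\le CA$. By (F1), the formula $b(w)=\lim_k\frac1kW(\mathcal J(kU))$ therefore extends $b$ to $\mathrm{Val}$, continuously on each set $\{A\le C\}$. The multiplier ideals are $\mathbb T$-invariant, so $b(w^{\mathbb T})=b(w)$.

*Step 2: every invariant $w\in\mathrm{Val}$ satisfies*
$$\int g(\alpha)\,(b(w)-y)_+\,\mathrm{DH}_{\mathbb T,w}\le1.\tag{6.3}$$

Fix $K>b(w)$ and put $\tilde u_t=\max(u_t,-Kt)$. By convexity, $f=-\lim_{t\downarrow0}\tilde u_t/t$ exists and takes values in $[0,K]$. By (6.2), $\int f\,\mathrm{MA}_g(0)\le1$.

Consider the forms $H_t$ of $\tilde u_t$ on one weight space $R_{m,\alpha}$. As $t'\to\infty$, the geodesics from $H_0$ to $H_{t'}$ subconverge to a ray $H_0e^{t\Lambda}\le H_t$. Here $\Lambda\ge0$ and $\operatorname{tr}\Lambda=\lim_{t\to\infty}t^{-1}\log\det H_t$. Comparing determinants gives $H_t\le e^{o(t)}H_0e^{t\Lambda}$. Let $(s_i)$ be an $H_0$-orthonormal eigenbasis of $\Lambda$, with eigenvalues $\lambda_i$. Concavity of $\log\det H_t$ gives
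$$\sum_i\lambda_i\le(m+1)\int f\sum_i|s_i|^2\,\mu_0.\tag{6.4}$$

For $\lambda>\lambda_i$ we have $\int_0^\infty H_t(s_i)e^{-\lambda t}dt<\infty$. In other words, $|s_i|^2|\zeta|^{2\lambda-2}e^{-(m+1)\tilde U}$ is integrable on $Y\times\mathbb D$, where $\tilde U=\max(U,K\log|\zeta|^2)$. For divisorial $w'$ this implies
$$w'(s_i)+\lambda+A(w')\ge(m+1)\min(b(w'),K).$$
Approximating $w$ as in (F1), we get
$$\lambda_i\ge\big((m+1)b(w)-w(s_i)-C_w\big)_+,\tag{6.5}$$
with $C_w$ independent of $m$.

After ordering, the numbers $w(s_i)$ are bounded termwise by the jumping numbers of $w$ on $R_{m,\alpha}$. Multiply (6.4) by $g(\alpha/m)/((m+1)N_m)$, sum over $\alpha$, and use (6.5). We find that the left side of (6.3) is at most
$$\limsup_m\int f\,B_m,\qquad B_m=N_m^{-1}\sum_ig(\alpha_i/m)|s_i|^2\mu_0,$$
where the sum now runs over an orthonormal basis of $R_m$.

It remains to show that $\int fB_m\to\int f\,\mathrm{MA}_g(0)$. The measure $\mu_0$ has the Bernstein–Markov property, so the unweighted Bergman measures converge weakly to $\mathrm{MA}(0)$ [BBW]. Along $\mathfrak t$-orbits, $\frac1m\log|s_i|^2$ has gradient $\pm(\alpha_i/m-\mathsf m_0)$ and uniformly bounded Hessian. Since $\sup|s_i|^2\le e^{o(m)}$, it follows that $|s_i|^2$ is exponentially small where $|\mathsf m_0-\alpha_i/m|\ge\varepsilon$. Hence $B_m\to\mathrm{MA}_g(0)$ weakly.

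By the mean value inequality, the densities of $B_m$ are locally uniformly bounded on $Y_{\rm reg}$. The limit does not charge $Y_{\rm sing}$. So the convergence also holds against the bounded Borel function $f$. This proves (6.3).

*Step 3: there are $\delta,C>0$ such that $b\le\max\{C,(1-\delta)A\}$ on $\mathrm{Val}$.*

We may assume that $w$ is invariant. Fix $\theta\in(0,1)$ with $|g((1-\theta)\alpha+\theta\alpha')-g(\alpha)|\le1/4$ on $P\times P$, and put $\delta=\theta/16$. Suppose that $b=b(w)$ is at least $\max\{8/\theta,(1-\delta)A(w)\}$. Semistability gives $S_g(w)\le(1+2\delta)b$. By (6.3),
$$\int g\,(y-b)_+\,\mathrm{DH}_{\mathbb T,w}\le1+S_g(w)-b\le\theta b/4.$$
So the set $\{y\le(1+\theta)b\}$ has $g$-mass at least $3/4$. On this set $b-(1-\theta)y\ge\theta^2b$.

Apply Lemma 2.1 to the integrand of (6.3), with $w$ as the first valuation and with a weight vector $s$ such that $w(s)=0$. We get $1\ge(1-\theta)^n\theta^2b/2$. This bounds $b$.

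*Step 4: the contradiction.* By (6.2), $\int_{t_0}^\infty e^{-t-L(u_t)}dt=\infty$ for every $t_0$. So $e^{-U}$ is not integrable near $\zeta=0$ against the product of $\mu_0$ and area measure. The valuative criterion of integrability [BBJ, §5 and Appendix B] gives divisorial or trivial $w_j$ with
$$b(w_j)\ge(1-1/j)(A(w_j)+1).$$
(Indeed, otherwise the ideals $\mathcal J(kU)^{p/k}$ would be klt with respect to this measure, for a fixed $p>1$ and all $k$. Hölder's inequality with $k$ large would then make $e^{-U}$ integrable.)

By Step 3, $A(w_j)$ is bounded. Take a limit point and replace it by its associated invariant valuation. We obtain an invariant $w$ with $b(w)\ge A(w)+1$. But (6.3) gives $b(w)\le S_g(w)+1$. So $\beta_g(w)\le0$, and $w$ is toric by stability.

Finally, we show that $b\le A$ on toric valuations, which is a contradiction. Let $\eta$ be integral, and pull $U$ back by the birational automorphism of $Y\times\mathbb D$ defined by $\eta$. This turns the extension of $\mathrm{wt}_\eta$ into the order of vanishing along $Y\times\{0\}$, and the Jacobian contributes $A(\mathrm{wt}_\eta)$. Therefore
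$$\sup\big((-t\eta)\cdot u_t\big)\le t\big(A(\mathrm{wt}_\eta)-b(\mathrm{wt}_\eta)\big)+O(1).$$
The left side is nonnegative by (6.2), so $b(\mathrm{wt}_\eta)\le A(\mathrm{wt}_\eta)$. This extends to rational $\eta$ by base change, and to real $\eta$ by continuity. ∎

### Passing to the limit

**Lemma 6.3.** *Let $u_j$ be bounded potentials with $\sup u_j=0$ and $L(u_j)\ge-C$. Suppose that $\mathrm{MA}_g(u_j)-\mu_{u_j}\to0$ in total variation. Then every $L^1$ limit point $u$ is a $g$-soliton. If $g$ has the form (1.3), then also*
$$u\le\inf_{r\ge0}\big((-r\xi)\cdot0+ar\big).\tag{6.6}$$

*Proof.* Pass to a subsequence converging to $u$. By Lemma 6.1, $\mathrm{MA}_g(u_j)\to\mu_u$ in total variation, and we may assume that the errors are summable. Let $\sigma_j$ be the infimum of the measures $\mu_u$ and $\mathrm{MA}_g(u_k)$, $k\ge j$. Then $\sigma_j\uparrow\mu_u$.

Locality and monotone continuity imply that the condition $\mathrm{MA}_g\ge\sigma_j$ is preserved by finite maxima and by increasing limits. So it holds for $\hat u_j=(\sup_{k\ge j}u_k)^*$. By locality,
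$$\mathrm{MA}_g(\max(\hat u_j,-r))\ge\mathbf 1_{\{u>-r\}}\sigma_j.$$
Since $\hat u_j\downarrow u$, letting $j\to\infty$ and then $r\to\infty$ gives $\mathrm{MA}_g(u)\ge\mu_u$. The left side has mass at most one, so equality holds.

Now let $g$ be as in (1.3). Fix $r>0$ and put $F(\psi)=(\psi-(-r\xi)\cdot\psi-ar)_+$. For smooth $\psi$, convexity shows that $\langle\mathsf m_\psi,\xi\rangle>a$ wherever $F(\psi)>0$. So $F(\psi)\,\mathrm{MA}_g(\psi)=0$. This identity extends to bounded $\psi$ by decreasing approximation and quasi-continuity.

Hence $\int\min(F(u_j),1)\,\mu_{u_j}\to0$, and $F(u)=0$ almost everywhere. Therefore $u\le(-r\xi)\cdot u+ar\le(-r\xi)\cdot0+ar$. ∎

### Proof of Theorem D

Since $0\in\operatorname{int}P$, there is a positive weight with barycenter $0$. Take its convex combination with $g$, smooth the result, and correct it by a small affine function. This gives smooth weights $g_\varepsilon>(1-\varepsilon)g$ with barycenter $0$ that converge uniformly to $g$.

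Let $E$ be the unweighted energy and let $\varepsilon<\gamma/2$. For bounded centered $u$, Proposition 6.2 gives
$$L(u)-E_{g_\varepsilon}(u)\ge\tfrac\gamma2|E_g(u)|+\varepsilon'|E(u)|-C,$$
where $\varepsilon'=\min_P(g_\varepsilon-(1-\varepsilon)g)>0$ and $C$ is independent of $\varepsilon$.

Thus $L-E_{g_\varepsilon}$ is coercive modulo $\mathbb T$. For a smooth positive weight, such coercivity yields a bounded minimizer, which is a soliton [BW, HL1]. Choose a centered minimizer $u_\varepsilon$. Comparison with the potential $0$ bounds $|E_g(u_\varepsilon)|$ uniformly. Proposition 6.2 then bounds $L(u_\varepsilon)$ from below. The total variation of $\mathrm{MA}_g(u_\varepsilon)-\mu_{u_\varepsilon}$ is at most $\|g-g_\varepsilon\|_\infty$. Lemma 6.3 produces a $g$-soliton. ∎

### Proof of Theorem C (2) and (3)

The soliton just constructed satisfies (6.6). Note that $\max_P\langle\cdot,\xi\rangle-a=\tau(v)-c$.

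If $c>\tau(v)$, then $g$ is positive on $P$, and the bound on $E_g$ shows that $u$ has finite energy. So $e^{-u}\in L^p(\mu_0)$ for all finite $p$, and $u$ is bounded by the Kołodziej estimate [BW, Theorem 1.2].

If $c<\tau(v)$, there are $\mathbb T$-fixed points with $\langle\mathsf m_0,\xi\rangle>a$. At such a point, every $s_i$ in (6.1) with $\langle\alpha_i,\xi\rangle\le am$ vanishes. Let $\Sigma$ be the sum of their squared norms. By (6.1) and (6.6), there are $C,\delta>0$ with $e^{mu}\le e^{Cr}\Sigma+e^{-\delta r}$ for all $r\ge0$. Optimizing in $r$ gives $u\le\delta'\log\Sigma+O(1)$ for some $\delta'>0$. This proves (2).

For (3), write $g_t=g(\mathsf m_{\phi_t})$ and integrate against $\omega_t^n/V$. Invariance of $L$ gives $\int\langle\mathsf m_{\phi_t},\xi\rangle e^{\rho_t}=0$. Hence $\int g_te^{\rho_t}\ge a=\int g_t^2$. By (1.1),
$$\int(e^{\rho_t}-g_t)^2\le\mathcal R(\omega_t)-\kappa^2\longrightarrow0.$$
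The same inequality gives
$$\frac d{dt}(L-E_g)(\phi_t)=-\int e^{\rho_t}(e^{\rho_t}-g_t)\le-\int(e^{\rho_t}-g_t)^2\le0.$$
By this monotonicity and Proposition 6.2, $E_g$ and $L$ are bounded on the centered representatives of $\omega_t$. By the preceding limit, these representatives satisfy the total variation hypothesis of Lemma 6.3. So all their limit points are solitons satisfying (6.6), and the proof of (2) applies to them. ∎
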